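\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand\P{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\one{{\mathbf 1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator*{\argmax}{arg\,max}

\title[The number of atoms of the Gaussian NPMLE]{A central limit theorem for the number of atoms of the Gaussian NPMLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number of atoms of the nonparametric maximum likelihood estimator of a Gaussian location mixture when the $n$ observations come from a finite mixture, such as $N(0,1)$. We prove that this number is asymptotically normal, with centering $\kappa\sqrt{2\log n}$ and variance $\sigma^2\sqrt{2\log n}$. The positive constants $\kappa$ and $\sigma$ do not depend on the true mixture. This settles a problem of Polyanskiy and Wu.
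\end{abstract}

\maketitle

\section{Introduction}

Let $X_1,\dots,X_n$ be independent observations with density $f=\varphi*\pi_0$, where $\varphi$ is the standard normal density and $\pi_0$ is a probability measure on $\R$. The nonparametric maximum likelihood estimator (NPMLE) of $\pi_0$ is
$$\hat\pi=\argmax_{\pi}\sum_{i=1}^n\log(\varphi*\pi)(X_i),$$
where $\pi$ ranges over all probability measures on $\R$. It is a basic tool for mixture models and empirical Bayes methods. We write $N_n(S)$ for the number of atoms of $\hat\pi$ in a set $S$.

The estimator goes back to Kiefer and Wolfowitz \cite{KW} in 1956. By the work of Lindsay \cite{Lin} and Lindsay and Roeder \cite{LR}, it is unique and discrete, with $N_n(\R)\le n$. Far fewer atoms are seen in practice, and on numerical grounds Koenker and Gu \cite{KG} suggested the bound $O(\sqrt n)$. In 2020, Polyanskiy and Wu proved a much stronger estimate, which they called self-regularization.

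\begin{theorem}\cite[Theorem 1]{PW}\label{thm:PW}
If $\pi_0$ is subgaussian, then $N_n(\R)=O(\log n)$ with probability tending to one.
\end{theorem}

The order $\log n$ is attained when $\pi_0$ is a nondegenerate Gaussian, because a mixture with fewer components cannot approximate $f$ well enough \cite[Remark 1]{PW}. This argument gives nothing when $\pi_0$ has finite support, since every surplus atom is then produced by sampling noise. In \cite[Section 5.6]{PW}, Polyanskiy and Wu asked for a lower bound in this case. They pointed to the Grenander estimator, whose number of pieces for uniform data is asymptotically $N(\log n,\log n)$ \cite{GL}. We consider their question in the following strong form.

\begin{problem}\label{prob}
Suppose that the data come from a finite Gaussian mixture, for instance from $N(0,1)$. How fast does $N_n(\R)$ grow, and does it obey a limit law like the one for the Grenander estimator?
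\end{problem}

Our main theorem answers both parts.

\begin{theorem}\label{thm:clt}
There are absolute constants $\kappa,\sigma\in(0,\infty)$ such that, for every finitely supported $\pi_0$,
$$\frac{N_n(\R)-\kappa\sqrt{2\log n}}{\sigma\,(2\log n)^{1/4}}\longrightarrow N(0,1)\quad\text{in distribution as }n\to\infty.$$
\end{theorem}

Thus the true number of components affects neither the leading term nor the fluctuations.

To describe the constants, let $Z$ be the centered stationary Gaussian process with covariance $K(\theta)=e^{-\theta^2/2}$. We show that almost surely exactly one locally finite measure $\mu\ge0$ solves the obstacle problem
\begin{equation}\label{eq:obstacle}
K*\mu\ge Z\ \text{ on }\R,\qquad K*\mu=Z\ \text{ on }\supp\mu.
\end{equation}
Write $N_\mu(S)=\#(S\cap\supp\mu)$. Then
$$\kappa=\E N_\mu([0,1)),\qquad \sigma^2=\lim_{t\to\infty}t^{-1}\Var N_\mu([0,t)).$$
We do not have closed forms for these numbers.

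The proof also locates the atoms. The data extend to about $\pm\sqrt{2\log n}$, but nearly all atoms lie in the middle half of this range.

\begin{theorem}\label{thm:unif}
Let $\pi_0$ be finitely supported. The empirical distribution of the points $\theta/\sqrt{(\log n)/2}$, $\theta\in\supp\hat\pi$, converges weakly in probability to the uniform distribution on $[-1,1]$.
\end{theorem}

\subsection{Related literature}

Our strategy comes from the work of Can and Nguyen \cite{CN} on real zeros of Kac polynomials. In a bulk region, they couple the polynomial with a stationary Gaussian process so closely that the two zero counts are equal with high probability. They then transfer a theorem about the stationary count, and treat the remaining edge region by Jensen's inequality. Jensen-type bounds were first applied to the NPMLE in \cite{PW}.

The process $Z$ and the threshold $\sqrt{(\log n)/2}$ are known from the test of one normal component against two. See Hartigan \cite{Har}, Bickel and Chernoff \cite{BC}, and Liu and Shao \cite{LS}; our use of strong approximation follows \cite{BC}. Jiang and Zhang \cite{JZ} obtained a lower bound of order $\sqrt{\log n}$ for the nonparametric likelihood ratio. Zhang and Volgushev \cite{ZV} studied that ratio for finite mixtures and a bounded parameter set. Polyanskiy and Sellke \cite{PS} proved that the optimality conditions of the NPMLE are generically strict for fixed $n$. Section \ref{sec:stab} gives a quantitative statement of this kind for the Gaussian limit.

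A recent preprint of Han, Shen and Wu \cite{HSW} treats self-regularization and structural adaptation in all dimensions. We have not seen its full text, and we claim no priority for bounds on the order of magnitude of $N_n(\R)$. We know of no earlier result that gives the leading constant or a limit law.

\subsection{Difficulties and main techniques}

The atoms of $\hat\pi$ are real zeros of an entire function $D$, the gradient of the log-likelihood. Put $b=\sqrt{2\log n}$.

\begin{itemize}
\item \emph{The bulk}, where $|\theta|<b/2$ and $|\theta|$ is not close to $0$ or $b/2$. Here a normalization of $D$ is close to $Z-K*\nu$, where $\nu$ is a reweighting of $\hat\pi$ itself. Two difficulties arise that are absent for random polynomials.

First, $\nu$ depends on all of the noise. We use long intervals on which $Z$ is negative. They carry no atoms and screen off what lies beyond them.

Second, the zeros are double, so a small perturbation could split or destroy an atom. We show that this is unlikely by truncating $Z$ to a Weyl polynomial. The solution of the truncated problem has a density that is the modulus of a polynomial times a slowly varying factor, and such a density cannot concentrate near degenerate configurations.

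\item \emph{The edges}. These have total length comparable to $b$, and we must show that they hold only $o(\sqrt b)$ atoms. Beyond $b/2$, another normalization of $D$ is polynomially bounded on a disc of diameter $b/2$. Its noise has the $\sech$ correlation of a Kac polynomial. This supplies the lower bounds that Jensen's inequality needs.
\end{itemize}

\subsection{Outline}
Section \ref{sec:prep} collects the results we quote. Section \ref{sec:bulk} treats the bulk, using a stability lemma that is proved in Section \ref{sec:stab}. Section \ref{sec:edge} treats the edges and deduces Theorems \ref{thm:clt} and \ref{thm:unif}.

\medskip
{\bf Notations.} The letters $c,C$ denote positive constants that may depend on $\pi_0$ and change from line to line. We write $A\ll B$ for $|A|\le CB$, and ``whp'' for ``with probability tending to one''. For functions on $\R$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to $L^2(\R)$. The $C^j$ norm is the largest supremum norm of the derivatives of order at most $j$.

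\section{Preliminaries}\label{sec:prep}

Write $\pi_0=\sum_{j=1}^kp_j\delta_{a_j}$ with $p_j>0$. After a translation we may assume that $a_1<\dots<a_k=0$. Throughout,
$$b=\sqrt{2\log n},\qquad s=b^{1/5},\qquad \hat f=\varphi*\hat\pi.$$

\subsection{Known facts on the NPMLE}
The entire function
$$D(z)=\sum_{i=1}^n\frac{\varphi(X_i-z)}{\hat f(X_i)}-n$$
satisfies the optimality conditions \cite[Section 2]{PW}
\begin{equation}\label{eq:kkt}
D\le0\ \text{ on }\R,\qquad D=0\ \text{ on }\supp\hat\pi.
\end{equation}
The atoms are critical points of $D$, so they lie in $[\min X_i,\max X_i]$. Zhang \cite{Zh} proved that $\E\|\hat f^{1/2}-f^{1/2}\|_2^2\ll(\log n)^2/n$; see also \cite{PW}. Since $n\int_b^\infty\varphi\ll1/b$, whp
\begin{equation}\label{eq:basic}
\text{all data and atoms lie in }[a_1-b,b],\qquad \|\hat f^{1/2}-f^{1/2}\|_2^2\le b^5/n.
\end{equation}

\subsection{Strong approximation}
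Let $\alpha=\sum_i\delta_{X_i}-nf\,dx$. By the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}, for each $n$ the sample can be coupled with a white noise $W$ on $\R$ so that whp
\begin{equation}\label{eq:kmt}
\Big|\alpha(J)-\sqrt n\Big(W(\sqrt f\,\one_J)-W(\sqrt f)\int_Jf\Big)\Big|\le b^3\quad\text{for all intervals }J.
\end{equation}
We write $W(J)=W(\one_J)$. Whp we also have $|W(\sqrt f)|\le b$, and $|W(J)|\le b+\sup_{x\in J}|x|$ for all bounded intervals $J$.

We often integrate by parts in the following form. If $m$ is a signed measure, a white noise, or a sum of these, then
\begin{equation}\label{eq:parts}
\Big|\int_JG\,dm\Big|\le\Big(\sup_J|G|+\int_J|G'|\Big)\sup_{J'\subset J}|m(J')|,
\end{equation}
where $J'$ ranges over intervals.

\subsection{Jensen's inequality}

\begin{lemma}\label{lem:jensen}
Let $G$ be analytic with $|G|\le M$ on the disc $|z-z_0|\le\rho$. Let $z_1$ be an interior point with $G(z_1)\ne0$, and put $\mathcal J=\log(M/|G(z_1)|)$.
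\begin{itemize}
\item[(a)] If $\delta\le1/4$ and $|z_1-z_0|\le\delta\rho$, then $G$ has at most $\mathcal J/\log\frac1{3\delta}$ zeros in $|z-z_0|\le\delta\rho$.
\item[(b)] Suppose that a real interval $[x_1,x_2]$ is a diameter of the disc and contains $z_1$. Put $\lambda(z)=(z-x_1)/(x_2-z)$. For $\Lambda\ge1$, at most $\Lambda\mathcal J$ real zeros $\theta$ satisfy $\Lambda^{-1}\le\lambda(\theta)/\lambda(z_1)\le\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Poisson--Jensen formula, the sum over the zeros of the Green function with pole $z_1$ is at most $\mathcal J$. In (a), each zero contributes at least $\log\frac{1-\delta^2}{2\delta}$. In (b), $\lambda$ maps the disc onto the right half-plane, so each zero contributes $\log\frac{\lambda(\theta)+\lambda(z_1)}{|\lambda(\theta)-\lambda(z_1)|}\ge2/\Lambda$.
\end{proof}

\section{The bulk}\label{sec:bulk}

For complex $z$ and a measure $\nu$, put
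$$g_z(x)=(2\pi)^{-1/4}e^{-(x-2z)^2/4},\qquad g_\nu=\int g_\theta\,d\nu(\theta),\qquad Z(z)=W(g_z).$$
For real arguments, $\langle g_\theta,g_{\theta'}\rangle=K(\theta-\theta')$. Hence $Z$ has covariance $K$ on $\R$, and $K*\nu(\theta)=\langle g_\theta,g_\nu\rangle$. In this section we show that, in the bulk, $\hat\pi$ and the solution of \eqref{eq:obstacle} have exactly the same number of atoms.

\begin{theorem}\label{thm:bulk}
Let $W$ be as in \eqref{eq:kmt}, and let $\mu$ solve \eqref{eq:obstacle}. Whp, for all integers $j\in[s,b/2-s]$, the interval $I_j=[j,j+1)$ satisfies
$$N_n(I_j)=N_\mu(I_j),\qquad N_n(a_1-I_j)=N_\mu(a_1/2-I_j).$$
\end{theorem}

\subsection{The limiting point process}
In this subsection and in Section \ref{sec:stab}, $T$ is large and $L=\log T$. We say that an event is \emph{overwhelming} if it fails with probability $O_A(T^{-A})$ for every $A$.

\begin{definition}
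A \emph{$T$-solution} is a pair $(\nu,R)$, where $\nu\ge0$ is a measure on $\R$ of mass at most $e^T$ and $R\in C^2[-T,T]$, such that
$$R\le0,\qquad R=0\ \text{ on }[-T,T]\cap\supp\nu,\qquad \|R-Z+K*\nu\|_{C^2[-T,T]}\le e^{-L^2}.$$
\end{definition}

If a unit interval $I\subset[-T,T]$ contains a point $\theta$ of $\supp\nu$, then $e^{-1/2}\nu(I)\le K*\nu(\theta)\le Z(\theta)+1$. So in all cases
\begin{equation}\label{eq:mass}
\nu(I)\le2\big(1+\max_I|Z|\big).
\end{equation}
The same bound holds on every unit interval for a solution of \eqref{eq:obstacle}.

We need three lemmas. The first says that all $T$-solutions are close to each other away from $\pm T$.

\begin{lemma}\label{lem:screen}
The following event is overwhelming. We have $|Z(\theta)|\le\log(T+|\theta|)$ on $\R$, and there is an interval $J$ with $[-T/2,T/2]\subset J\subset[-3T/4,3T/4]$ such that any two $T$-solutions $(\nu,R)$ and $(\tilde\nu,\tilde R)$ satisfy
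$$\|g_{\nu|_J}-g_{\tilde\nu|_J}\|_2+\|R-\tilde R\|_{C^2(J)}\le e^{-cL^2}.$$
\end{lemma}

The second upgrades closeness to equality of counts. It is proved in Section \ref{sec:stab}.

\begin{lemma}\label{lem:stab}
Fix $A>0$. Outside an event of probability $O_A(T^{-A})$, the number $\#([0,1)\cap\supp\nu)$ is the same for all $T$-solutions $(\nu,R)$ and is at most $L$.
\end{lemma}

The third, which we deduce from the first two, describes the limit.

\begin{lemma}\label{lem:limit}
\begin{itemize}
\item[(i)] Almost surely \eqref{eq:obstacle} has a unique solution $\mu$. It is a measurable function of $Z$ that commutes with translations and reflections.
\item[(ii)] With overwhelming probability, $(\mu|_{[-2T,2T]},Z-K*\mu)$ is a $T$-solution.
\item[(iii)] The constants $\kappa$ and $\sigma$ exist and lie in $(0,\infty)$, and $(N_\mu([0,t))-\kappa t)/(\sigma\sqrt t)$ converges in distribution to $N(0,1)$ as $t\to\infty$.
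\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:screen}]
The bound on $Z$ follows from the Gaussian tail of $\max_{[0,1]}|Z|$ and a union bound.

Call an interval of length $c_0L$ a \emph{gap} if $Z\le-1$ on it. We have $\P(\max_{[0,1]}Z\le-2)>0$, as one sees by shifting $W$ by a large negative multiple of $g_0$. Since $K\ge0$, Slepian's inequality gives $\P(\max_{[0,c_0L]}Z\le-2)\ge T^{-1/4}$ for a small constant $c_0$.

Take $c\sqrt T$ intervals $Q_i\subset[T/2,3T/4]$ of length $c_0L$ at mutual distances at least $\sqrt T$. On $Q_i$, replace $W$ by its restriction to the $\sqrt T$-neighborhood of $\{2\theta:\theta\in Q_i\}$. The resulting processes are independent. With probability $1-O(e^{-cT})$, each differs from $Z$ by at most $1/2$ on its interval. Each is at most $-3/2$ there with probability at least $T^{-1/4}/2$. So with overwhelming probability $[T/2,3T/4]$ contains a gap, and so does $[-3T/4,-T/2]$. Let $J$ be the interval between these two gaps.

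For any $T$-solution, $R\le Z+e^{-L^2}<0$ on a gap, so $\nu$ has no mass there. By \eqref{eq:mass} and $\nu(\R)\le e^T$, the function $K*(\nu-\nu|_J)$ has $C^2(J)$ norm at most $e^{-cL^2}$. With $\delta=\nu|_J-\tilde\nu|_J$, we get
\begin{equation}\label{eq:diff}
\|R-\tilde R+K*\delta\|_{C^2(J)}\le e^{-cL^2}.
\end{equation}
On the other hand,
$$\int(R-\tilde R)\,d\delta=-\int_JR\,d\tilde\nu-\int_J\tilde R\,d\nu\ge0.$$
Therefore $\|g_\delta\|_2^2=\int K*\delta\,d\delta\ll TLe^{-cL^2}$. Finally, $\|K*\delta\|_{C^2}\ll\|g_\delta\|_2$ by the Cauchy--Schwarz inequality, and \eqref{eq:diff} gives the bound on $R-\tilde R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
For a continuous function $V$ on $[-T,T]$, the functional $2\int V\,d\nu-\|g_\nu\|_2^2$ is strictly concave and coercive on nonnegative measures on $[-T,T]$. So it has a unique maximizer $\nu_T[V]$, which depends continuously on $V$ in the weak topology. The first order conditions say that $K*\nu_T[V]\ge V$ on $[-T,T]$, with equality on the support.

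Almost surely $Z$ grows at most logarithmically. By \eqref{eq:mass}, the measures $\nu_T[Z]$ are vaguely precompact, and along a convergent subsequence $K*\nu_T[Z]$ converges locally uniformly. Every support point of the limit is a limit of support points. So each limit as $T\to\infty$ solves \eqref{eq:obstacle}.

On the event of Lemma \ref{lem:screen}, \eqref{eq:mass} shows that every solution of \eqref{eq:obstacle} yields a $T$-solution as in (ii). Almost surely this event holds for all large integers $T$. Hence any two solutions satisfy $K*\mu=K*\tilde\mu$. They are tempered measures, so the Fourier transform gives $\mu=\tilde\mu$. This proves (i) and (ii).

Put $Y_j=N_\mu([j,j+1))$. By (ii) and Lemma \ref{lem:stab}, $\P(Y_0>\log T)=O_A(T^{-A})$, so $Y_0$ has all moments. Also $\kappa=\E Y_0>0$, since otherwise $\mu=0$ and $Z\le0$ almost surely.

Let $Z_T(\theta)=W(g_\theta\one_{[-4T,4T]})$. With overwhelming probability $\|Z-Z_T\|_{C^2[-T,T]}\le e^{-T}$, and $(\nu_T[Z_T],Z_T-K*\nu_T[Z_T])$ is a $T$-solution. Let $Y^{(T)}$ be the minimum of $L$ and the number of support points of $\nu_T[Z_T]$ in $[0,1)$. It depends only on the noise in $[-4T,4T]$, and Lemma \ref{lem:stab} gives
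$$\E|Y_0-Y^{(T)}|^2=O_A(T^{-A})\quad\text{for every }A.$$
Thus $\Cov(Y_0,Y_j)=O_A(|j|^{-A})$, and $S_t=N_\mu([0,t))-\kappa t$ satisfies
\begin{equation}\label{eq:var}
\E S_m^2=\sigma^2m+O(1)\quad(m=1,2,\dots),\qquad\text{where }\sigma^2=\sum_j\Cov(Y_0,Y_j).
\end{equation}
The sequence $(Y_j)$ is a stationary function of an iid sequence, namely the restrictions of $W$ to the intervals $[2j,2j+2)$. The $L^2$ errors of its finite-range approximations are summable. For such sequences the central limit theorem holds whenever $\sigma>0$ \cite[Theorem 21.1]{Bil}.

To prove that $\sigma>0$ we use a known argument on bounded fluctuations; compare \cite{AGL}. Let $\tau_t$ be the shift $Z\mapsto Z(t+\cdot)$, which is mixing. If $\sigma=0$, then $(S_t)_{t\ge0}$ is bounded in $L^2$ by \eqref{eq:var}. Let $U$ be a weak limit point of $-m^{-1}\int_0^mS_u\,du$. Since $S_u\circ\tau_t=S_{u+t}-S_t$, we have $U\circ\tau_t-U=S_t$. The variable $S_t+\kappa t$ is an integer, so
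$$e^{2\pi iU}\circ\tau_t=e^{-2\pi i\kappa t}e^{2\pi iU}\quad\text{for all }t\ge0.$$
A mixing flow has only constant eigenfunctions. Hence $\kappa=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bulk}}
Put $r=(p_k\varphi/f)^{1/2}$. Then $0<r\le1$ and $r'\ll1$ on $\R$, while $|r-1|+|r'|\ll e^{-cx}$ for $x\ge0$. Define the finite signed measure
$$\omega=\sqrt{f/n}\,\Big(\sum_i\frac{\delta_{X_i}}{\hat f(X_i)}-n\,dx\Big).$$
Since $\varphi(x-z)=e^{z^2/2}g_z(x)\sqrt{\varphi(x)}$, we have
\begin{equation}\label{eq:Rn}
R_n(z):=\sqrt{p_k/n}\;e^{-z^2/2}D(z)=\int g_z\,r\,d\omega.
\end{equation}
Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Set
$$u=\hat f/f-1,\qquad v=\sqrt{nf}\,u,\qquad d\hat\nu(\theta)=\sqrt{n/p_k}\,(1-\chi(\theta))e^{\theta^2/2}\,d\hat\pi(\theta),$$
and let $B=[a_1-b+1,b-1]$. Note that $nf\ge ce^b$ on $B$.

\begin{lemma}\label{lem:ratio}
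The following hold whp.
\begin{itemize}
\item[(i)] $u\ge-n^{-1/3}$ on $[a_1-b,b]$.
\item[(ii)] $|v|+|v'|\le b^C$ on $B$, and hence $|u|+|u'|\le e^{-cb}$ on $B$.
\item[(iii)] $g_{\hat\nu}\le b^C$ on $[0,b-1]$, and $v=g_{\hat\nu}+O(e^{-cs})$ on $[s/4,b-1]$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:omega}
Whp, $|\omega(J)|\le b^C$ for all intervals $J$, and
$$\omega(J)=W(J)-\int_Jg_{\hat\nu}+O(e^{-cs})\quad\text{for all intervals }J\subset[s/4,b-1].$$
\end{lemma}

We first deduce the theorem. Let $\nu$ be the restriction of $\hat\nu$ to $[s/4,b/2-s/4]$. Its mass is at most $b^C$, because $\hat\nu([\theta-1,\theta+1])\ll g_{\hat\nu}(2\theta)$. On $B'=[3s/4,b-3s/4]$ we have
$$0\le g_{\hat\nu}-g_\nu\le e^{-cs^2}\big(g_{\hat\nu}(s/2)+g_{\hat\nu}(b-s/2)\big)\le b^Ce^{-cs^2}.$$
Let $\theta\in[s/2,b/2-s/2]$. Then $2\theta$ is at distance at least $s/4$ from the complement of $B'$. By \eqref{eq:parts}, this complement contributes $O(e^{-cs^2})$ to each of $\int g_\theta r\,d\omega$, $W(g_\theta)$ and $\langle g_\theta,g_\nu\rangle$. On $B'$ we apply Lemma \ref{lem:omega} and \eqref{eq:parts}. The same reasoning applies to the first two $\theta$-derivatives. Thus whp
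\begin{equation}\label{eq:approx}
\|R_n-Z+K*\nu\|_{C^2[s/2,\,b/2-s/2]}\le e^{-cs}.
\end{equation}

Take $T=s/2$ and an integer $j\in[s,b/2-s]$. By \eqref{eq:kkt} and \eqref{eq:approx}, the pair $(\nu,R_n)$, translated by $-j$, is a $T$-solution for $Z(j+\cdot)$. Lemma \ref{lem:limit}(ii) gives a second one, coming from $\mu$. Apply Lemma \ref{lem:stab} with $A=6$ and sum the failure probabilities over the $O(T^5)$ values of $j$. This gives $N_n(I_j)=N_\mu(I_j)$ for all $j$, whp.

The other identity is the same statement for the sample $(a_1-X_i)$ and the reflected noise, whose process is $Z(a_1/2-\cdot)$. This proves Theorem \ref{thm:bulk}.

\begin{proof}[Proof of Lemma \ref{lem:ratio}]
Assume \eqref{eq:basic}. For the Hermite polynomials $He_j$ we have $\int\theta^j\,d(\hat\pi-\pi_0)=\int He_j\,(\hat f-f)$. By the Cauchy--Schwarz inequality, this is $O(b^Cn^{-1/2})$ for $j\le2k$.

As in \cite{WY,ZV}, we use the nonnegative polynomial $Q(\theta)=\prod_j(\theta-a_j)^2$, which satisfies $\int Q\,d\hat\pi=\int Q\,d(\hat\pi-\pi_0)$. A function $G$ differs from its Hermite interpolant at the double nodes $a_j$ by at most $\|G\|_{C^{2k}}Q$. Hence
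\begin{equation}\label{eq:moment}
\Big|\int G\,d(\hat\pi-\pi_0)\Big|\le b^Cn^{-1/2}\|G\|_{C^{2k}(\R)}.
\end{equation}
Taking $G=\varphi(x-\cdot)$ and $G=\varphi'(x-\cdot)$ proves (i) and (ii) on $[a_1,0]$. By symmetry it remains to consider $x\ge0$.

Write $u=u_0+u_1$, where
$$fu_0=\int\chi(\theta)\varphi(x-\theta)\,d(\hat\pi-\pi_0),\qquad fu_1=\int(1-\chi(\theta))\varphi(x-\theta)\,d\hat\pi\ge0.$$
By \eqref{eq:moment},
\begin{equation}\label{eq:u0}
|u_0(x)|+|u_0'(x)|\le b^Cn^{-1/2}e^{3x}\qquad(x\ge0),
\end{equation}
which gives (i).

Since $\min(u^2,|u|)\ll(\sqrt{1+u}-1)^2$, \eqref{eq:basic} and \eqref{eq:u0} imply
$$\int_0^bnf\min(u_1^2,u_1)\le b^C.$$
All atoms are $O(b)$, so $u_1'\ll bu_1$. Thus the integrand varies by a bounded factor on intervals of length $1/b$, and it is at most $b^C$ pointwise. On $[0,b-1]$ we have $nf\ge ce^b$, which forces $u_1\le1$. Hence
$$r\,g_{\hat\nu}=\sqrt{nf}\,u_1\le b^C\quad\text{on }[0,b-1].$$
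Together with $u_1'\ll bu_1$ and \eqref{eq:u0}, this proves (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:omega}]
With $\beta=(nf)^{-1/2}\alpha$, we have
$$\omega=\frac{\beta-v\,dx}{1+u}.$$
For $J\subset B$, \eqref{eq:kmt} and \eqref{eq:parts} give $\beta(J)=W(J)-W(\sqrt f)\int_J\sqrt f+O(e^{-cb})$. So both claims follow on $B$ from Lemma \ref{lem:ratio}. Outside $[a_1-b,b]$, whp $\omega=-\sqrt{nf}\,dx$, which has bounded total mass there. By symmetry it remains to consider $[b-1,b]$.

Divide this interval into $\lceil b\rceil$ equal cells. For a cell $Q$, put $n_Q=n\int_Qf$. Conditioning on the number of observations in $Q$ and using the Dvoretzky--Kiefer--Wolfowitz inequality gives $\E\sup_{J\subset Q}\alpha(J)^2\ll n_Q$. On $Q$, the function $(nf)^{-1/2}$ is monotone and $O((bn_Q)^{-1/2})$. Summing over the cells, we get $\E\sup_{J\subset[b-1,b]}|\beta(J)|\ll\sqrt b$.

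Whp the factor $1/(1+u)=f/\hat f$ is at most $2$ on $[b-1,b]$ and has derivative $O(b)$. Finally, $|v|/(1+u)\ll\sqrt n\,|\hat f^{1/2}-f^{1/2}|$ there, and this has integral at most $b^C$ by \eqref{eq:basic}.
\end{proof}

\section{Proof of Lemma \ref{lem:stab}}\label{sec:stab}

We construct one $T$-solution from a polynomial problem, prove that it is far from degenerate, and compare all other $T$-solutions with it.

\subsection{A polynomial model}
The generating function of the Hermite polynomials gives $e^{z^2/2}g_z=\sum_jh_jz^j/\sqrt{j!}$, where the functions $h_j=He_j\sqrt{\varphi/j!}$ are orthonormal. Hence
$$Z(z)=e^{-z^2/2}\sum_{j\ge0}\xi_j\frac{z^j}{\sqrt{j!}},$$
where the $\xi_j=W(h_j)$ are independent standard Gaussians. We use the Fock norm
$$\Big\|\sum_jc_jz^j\Big\|^2=\sum_jj!\,|c_j|^2$$
and its inner product. For a real polynomial $H$, there is an $h\in L^2(\R)$ with
\begin{equation}\label{eq:repr}
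e^{-\theta^2/2}H(\theta)=\langle h,g_\theta\rangle,\qquad\|h\|_2=\|H\|.
\end{equation}
For any polynomial $H$,
\begin{equation}\label{eq:fock}
|H(z)|\le\|H\|e^{|z|^2/2},\qquad \|H/(z-z_0)\|\le\|H\|\ \text{ if }H(z_0)=0.
\end{equation}
The last inequality is clear for $z_0=0$. The general case follows by the unitary map $H\mapsto H(z+z_0)e^{-z\bar z_0-|z_0|^2/2}$ of Fock space.

Let $d=\lceil T^3\rceil$, and let $\mathcal P$ be the space of real polynomials of degree at most $2d$. Then $F=\sum_{j\le2d}\xi_jz^j/\sqrt{j!}$ is a standard Gaussian vector in $\mathcal P$. Evaluation at $\theta$ is represented by $\Gamma_\theta=\sum_{j\le2d}(\theta z)^j/j!$. The unit vectors $e_\theta=\Gamma_\theta/\|\Gamma_\theta\|$, together with their limit $e_\infty=z^{2d}/\sqrt{(2d)!}$, form a compact set.

The polynomial $q=\sum_{j\le d}z^{2j}/\sqrt{(2j)!}$ satisfies $\langle q,e_\theta\rangle\ge1/3$. Indeed, each odd term of $\sum_{j\le2d}|\theta|^j/\sqrt{j!}$ is at most $2^{1/4}$ times the geometric mean of its neighbors. So the convex cone generated by the $e_\theta$ is closed. Projecting onto it gives the unique decomposition
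\begin{equation}\label{eq:moreau}
F=M-H,\qquad M\text{ in the cone},\qquad H\ge0\text{ on }\R,\qquad\langle M,H\rangle=0.
\end{equation}
Write $M$ as a finite sum $\sum_ic_ie_{\theta_i}$ with $c_i>0$ and distinct $\theta_i\in\R\cup\{\infty\}$. Then $\langle e_{\theta_i},H\rangle=0$ for each $i$. If $\|F\|\le d$, then
\begin{equation}\label{eq:size}
\|H\|\le d,\qquad\sum_ic_i\le3\|q\|\,\|M\|\le d^2.
\end{equation}
For finite $\theta_i$ put $w_i=c_i/\|\Gamma_{\theta_i}\|$, and define
$$\nu_*=\sum_{|\theta_i|\le2T}w_ie^{\theta_i^2/2}\delta_{\theta_i},\qquad R_*(z)=-e^{-z^2/2}H(z).$$

\begin{lemma}\label{lem:model}
The following hold with overwhelming probability.
\begin{itemize}
\item[(i)] $\|F\|\le d$, and $(\nu_*,R_*)$ is a $T$-solution.
\item[(ii)] $H\not\equiv0$, and $H$ has $O(L/\log L)$ zeros in $|z|<3$, counted with multiplicity.
\item[(iii)] If $U$ is the quotient of $H$ by the monic polynomial with these zeros, then $U\ge e^{-L^{3/2}}$ on $[-2,2]$.
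\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:nondeg}
Fix $A>0$. Put $\eta=T^{-A}d^{-10}$ and $\gamma=\exp(-C_AL^2/\log L)$, where $C_A$ is large. With probability $1-O_A(T^{-A})$, the following hold.
\begin{itemize}
\item[(i)] Each $\theta_i\in[-3,3]$ has $w_i\ge\eta$ and lies at distance at least $\eta$ from $0$, from $1$ and from the other $\theta_j$.
\item[(ii)] $R_*\le-\gamma\Delta^2$ on $[-2,2]$, where $\Delta(x)=\min(1,\min_i|x-\theta_i|)$.
\end{itemize}
\end{lemma}

\subsection{Deduction of Lemma \ref{lem:stab}}
Work on the events of Lemmas \ref{lem:screen}, \ref{lem:model} and \ref{lem:nondeg}. Let $(\nu,R)$ be any $T$-solution. Let $J$ and $\ep=e^{-cL^2}$ be the interval and the bound in Lemma \ref{lem:screen}. For large $T$, $\ep$ is smaller than any fixed power of $\gamma$, and $\gamma$ is smaller than any fixed power of $1/T$.

For $\theta_i\in[0,1)$, put $J_i=[\theta_i-\gamma^2,\theta_i+\gamma^2]$. These intervals are disjoint and lie in $(0,1)$. On the rest of $[0,1]$ we have $R\le-\gamma^5+\ep<0$, so $\nu$ has no support point there.

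Next, $R_*''(\theta_i)\le-2\gamma$, and $R_*'''\ll d$ on $[0,1]$ by \eqref{eq:fock}. So $R$ is strictly concave on $J_i$. Since $R\le0$, it has at most one zero in $J_i$.

Suppose that $\nu(J_i)=0$. Apply \eqref{eq:repr} and \eqref{eq:fock} to $\zeta(\theta)=R_*(\theta)/(\theta-\theta_i)^2$. By Lemma \ref{lem:screen},
$$\Big|\int_J\zeta\,d\nu_*-\int_J\zeta\,d\nu\Big|\le d\ep.$$
The function $\zeta$ vanishes at the other atoms of $\nu_*$, so the first integral is at most $-\eta\gamma$. On $J\cap\supp\nu$ we have $|R_*|=|R_*-R|\le\ep$, and hence $|\zeta|\le\ep\gamma^{-4}$. By \eqref{eq:mass}, the second integral is $O(TL\ep\gamma^{-4})$. This is a contradiction.

So each $J_i$ contains exactly one support point of $\nu$. Hence $\nu$ and $\nu_*$ have equally many in $[0,1)$, and this number is at most $L$ by Lemma \ref{lem:model}(ii). This proves Lemma \ref{lem:stab}.

\begin{proof}[Proof of Lemma \ref{lem:model}]
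With overwhelming probability, $\|F\|\le d$, $|\xi_j|\le j$ for all $j>2d$, and the event of Lemma \ref{lem:screen} holds. Assume this. For $|\theta|\le2T$ we have $\|\Gamma_\theta\|\ge e^{\theta^2/2}/2$, so $\nu_*$ has mass at most $2d^2$. We claim that
\begin{equation}\label{eq:model}
R_*(z)=Z(z)-K*\nu_*(z)+O(e^{-T})\qquad(|\Re z|\le T+1,\ |\Im z|\le L).
\end{equation}
Since $d\ge T^3$, completing the series for $F$, and for $\Gamma_\theta$ with $|\theta|\le2T$, costs $O(e^{-T^2})$.

It remains to bound $e^{-z^2/2}e_\theta(z)$ for $2T<|\theta|\le\infty$. In the basis $z^j/\sqrt{j!}$, the squared coordinates of $e_\theta$ form a Poisson law of parameter $\theta^2$ conditioned to be at most $2d$. This law increases stochastically with $|\theta|$, so it gives mass at most $e^{-cT^2}$ to $\{j\le2T^2\}$. The Poisson law of parameter $|z|^2$ gives mass at most $e^{-cT^2}$ to $\{j>2T^2\}$. The Cauchy--Schwarz inequality on the two ranges gives $e^{-z^2/2}e_\theta(z)\ll e^{L^2-cT^2}$. With \eqref{eq:size}, this proves \eqref{eq:model}. Cauchy's estimates then give (i).

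For (ii) we use that $Z$ grows faster than $K*\nu_*$ in the imaginary direction. Let $y=L^{2/5}$. For integers $0\le x\le y$, the variables
$$\Re\big(e^{-y^2+2ixy}Z(x+iy)\big)=\int g_x(t)\cos(yt)\,dW(t)$$
have covariances $\frac12K(x-x')(1+O(e^{-2y^2}))$. The matrix $(K(x-x'))_{x,x'\in\mathbb Z}$ is bounded below, since its symbol is positive by Poisson summation. So the joint density of these variables is at most $C^y$. The probability that $|Z(x+iy)|\le L^2e^{y^2/2}$ for all these $x$ is therefore at most
$$(CL^2e^{-y^2/2})^y\le e^{-L^{6/5}/4}.$$
On the other hand, \eqref{eq:mass} gives $|K*\nu_*(x+iy)|\le e^{y^2/2}K*\nu_*(x)\ll Le^{y^2/2}$.

By \eqref{eq:model}, with overwhelming probability there is a point $z_1$ with $|z_1|\le\rho:=2L^{2/5}$ and $|H(z_1)|\ge1$. On $|z|\le\sqrt L$ we have $|H|\le de^{L/2}\le e^{CL}$. Lemma \ref{lem:jensen}(a) with $\delta=2L^{-1/10}$ gives (ii).

For (iii), note that $U\ge0$ on $\R$, that $\|U\|\le d$ by \eqref{eq:fock}, and that $|U(z_1)|\ge e^{-CL}$ by (ii). Also $|U|\le e^{CL}$ on $|z|\le2\rho$. The three circles theorem with radii $2,\rho,2\rho$ gives
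$$\max_{|z|\le2}|U|\ge e^{-CL\log L}.$$
The function $\log(de^5/|U|)$ is positive and harmonic in $|z|<3$. By Harnack's inequality it is $O(L\log L)$ throughout $|z|\le2$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nondeg}]
\emph{The law of the solution.} For $0\le m\le d$, let $\Omega_m$ be the set of triples $(\theta,w,G)$ such that $\theta\in\R^m$ has distinct coordinates, $w\in(0,\infty)^m$, and $G$ is a nonnegative polynomial of degree at most $2d-2m$. We regard $\Omega_m$ as a subset of $\R^{2d+1}$. Define the polynomial map
$$\Phi_m(\theta,w,G)=\sum_{i=1}^mw_i\Gamma_{\theta_i}-P^2G\in\mathcal P,\qquad\text{where }P=\prod_{i=1}^m(z-\theta_i).$$
This formula is the decomposition \eqref{eq:moreau} of its value. Any $2d+1$ distinct vectors $\Gamma_\theta$ are linearly independent. So the images $\Phi_m(\Omega_m)$ are disjoint, and $\Phi_m$ is $m!$-to-one on $\Omega_m$.

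If $H\not\equiv0$ and $e_\infty$ does not occur in $M$, then $F$ lies in one of these images. If $H\not\equiv0$ and $e_\infty$ does occur, then $\deg H\le2d-2$. In that case $F$ lies in one of finitely many polynomial images of spaces of dimension $m+(m+1)+(2d-2m-1)=2d$, which has probability zero.

By the area formula, on the event $H\not\equiv0$ the randomly labelled triple $(\theta,w,G)$ has density
$$\varrho_m=\frac{(2\pi)^{-d-1/2}}{m!}\,|\det D\Phi_m|\,e^{-\|\Phi_m\|^2/2}\quad\text{on }\Omega_m,$$
and $\sum_m\int\varrho_m\le1$. Set $\varrho_m=0$ outside $\Omega_m$. The determinant is a polynomial of degree at most $6d^2$, and this is all we need to know about it.

\emph{A bound along lines.} Let $\mathbf x\in\Omega_m$ satisfy $\|\Phi_m(\mathbf x)\|\le d$. Call a direction $\mathbf v$ \emph{admissible} at $\mathbf x$ if, for almost all $t\in[0,d^{-4}]$,
$$\mathbf x+t\mathbf v\in\Omega_m\quad\text{and}\quad\|\Phi_m(\mathbf x+t\mathbf v)-\Phi_m(\mathbf x)\|\le1/d.$$
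On such a segment the exponential factor in $\varrho_m$ changes by a bounded factor. By Markov's inequality for derivatives, a polynomial $p$ of degree at most $N$, where $N\ge1$, satisfies $\max_{[0,\tau]}|p|\le8N^2\tau^{-1}\int_0^\tau|p|$. Therefore
$$\varrho_m(\mathbf x)\ll d^8\int_\R\varrho_m(\mathbf x+t\mathbf v)\,dt.$$
Suppose that $\mathbf v$ is admissible at every point of a set $\mathcal B\subset\Omega_m\cap\{\|\Phi_m\|\le d\}$, and that each line $\{\mathbf x+t\mathbf v\}$ meets $\mathcal B$ in a set of $t$-measure at most $\ell$. Then Fubini's theorem gives
\begin{equation}\label{eq:line}
\int_{\mathcal B}\varrho_m\ll d^8\ell\int\varrho_m.
\end{equation}
If $\mathbf v$ moves only $G$, it may depend on $\theta$, since we can argue with $\theta$ fixed. We apply \eqref{eq:line} three times, always within $\{\|\Phi_m\|\le d\}$.

\emph{Positions.} Let $|\theta_i|\le3$. Increasing $\theta_i$ by $t\le d^{-4}$ changes $w_i\Gamma_{\theta_i}$ by $O(td^2)$ in norm, by \eqref{eq:size}. It multiplies $H=P^2G$ by $(1-t/(z-\theta_i))^2$, which changes $H$ by at most $3td$, by \eqref{eq:fock}. So this direction is admissible. The values of $\theta_i$ within $\eta$ of $0$, of $1$ or of another $\theta_j$ have measure $O(d\eta)$.

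\emph{Weights.} Increasing $w_i$ is also admissible when $|\theta_i|\le3$, and the values $w_i\in(0,\eta)$ have measure $\eta$. Summing these two bounds over $i$ and $m$, and using Lemma \ref{lem:model}, we find that (i) fails with probability $O_A(T^{-A})$.

\emph{The remaining factor.} Put $P_1=\prod_{|\theta_i|\ge3}(z-\theta_i)$. Call $\theta$ \emph{regular} if there is a nonnegative polynomial $G_0$ of degree at most $2d-2m$ with
$$\|P^2G_0\|\le d,\qquad P_1^2G_0\ge e^{-L^{3/2}}\ \text{ on }[-2,2].$$
On the event of Lemma \ref{lem:model}, the actual $\theta$ is regular. Indeed, let $G_0$ be the quotient of $G$ by the monic polynomial formed from its zeros in $|z|<3$. Then $G_0\ge0$, $\|P^2G_0\|\le\|H\|$ by \eqref{eq:fock}, and $P_1^2G_0=U$.

For each regular $\theta$, fix one such $G_0$. The direction $G\mapsto G+tG_0$ is admissible. The quantity $\min_{[-2,2]}P_1^2G$ is nonnegative on $\Omega_m$, and it increases in this direction at rate at least $e^{-L^{3/2}}$. By \eqref{eq:line} with $\ell=\eta$, outside an event of probability $O_A(T^{-A})$,
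$$P_1^2G\ge\eta e^{-L^{3/2}}\quad\text{on }[-2,2].$$

Finally, $H(x)=P_1^2(x)G(x)\prod_{|\theta_i|<3}(x-\theta_i)^2$. The product has $O(L/\log L)$ factors. By (i), all but the smallest are at least $\eta^2/4$, and the smallest is at least $\Delta(x)^2$. Since $\log(1/\eta)=O_A(L)$, this proves (ii).
\end{proof}

\section{Proof of Theorems \ref{thm:clt} and \ref{thm:unif}}\label{sec:edge}

It remains to bound the number of atoms outside the bulk.

\begin{lemma}\label{lem:edge}
Whp, $N_n([-2s,2s])+N_n([b/2-2s,\infty))\ll b^{0.42}\log b$.
\end{lemma}

Assume the lemma, and apply it also to the sample $(a_1-X_i)$. The resulting sets cover everything not covered by Theorem \ref{thm:bulk}. The intervals $I_j$ and $a_1/2-I_j$ in that theorem cover $[-b/2,b/2]$ apart from a set of length $O(s)$. The expected number of atoms of $\mu$ in this set is $O(s)$. Hence, whp,
$$\big|N_n(\R)-N_\mu([-b/2,b/2])\big|\le b^{0.43}=o(\sqrt b).$$
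Theorem \ref{thm:clt} now follows from Lemma \ref{lem:limit}(iii) and stationarity.

In the same way, for fixed $-1\le x_1<x_2\le1$, the ratio $N_n([x_1b/2,x_2b/2])/b$ tends to $\kappa(x_2-x_1)/2$ in probability. This proves Theorem \ref{thm:unif}.

\begin{proof}[Proof of Lemma \ref{lem:edge}]
By \eqref{eq:kkt} and \eqref{eq:basic}, it suffices to count the zeros of $D$ in $[-2s,2s]$ and $[b/2-2s,b]$.

By \eqref{eq:Rn}, \eqref{eq:parts} and Lemma \ref{lem:omega}, whp $|R_n(z)|\le b^Ce^{2(\Im z)^2}$ for all $z$. Since $Z$ is stationary and ergodic, whp each of $[s,2s]$ and $[b/2-2s,b/2-s]$ contains a point where $Z\le-1$. At such a point $R_n\le-1/2$, by \eqref{eq:approx}. Apply Lemma \ref{lem:jensen}(a) to the discs of radius $8s$ about $0$ and $b/2$. It shows that $D$ has $O(s^2)=O(b^{0.4})$ zeros within $2s$ of these two points.

For the rest we use
$$\Psi(z)=e^{z^2/2-zb}D(z)=(2\pi)^{-1/4}p_k^{-1/2}\int e^{z(x-b)+(b^2-x^2)/4}\,r(x)\,d\omega(x).$$
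Let $\Re z\ge b/2$ and $|z|\le2b$. For $x=b-y\le b$, the exponential equals $e^{-(z-b/2)y-y^2/4}$. So this range contributes at most $b^C$, by \eqref{eq:parts}. Whp there are no data beyond $b$, and then the range $x>b$ contributes $-(2\pi)^{-1/2}\int_0^\infty e^{(z-b)y-y^2/2}\,dy$. Therefore
\begin{equation}\label{eq:upper}
|\Psi(z)|\le b^Ce^{(\Re z-b)_+^2/2}\qquad(\Re z\ge b/2,\ |z|\le2b).
\end{equation}
We show below that whp
\begin{align}
&\Psi(b-t)\le-1/b\quad\text{for }t=s\text{ and }t=b^{0.6},\label{eq:low1}\\
&\Psi(b/2+t)\le-1/b\quad\text{for some }t\in[b^{0.6},b^{0.605}].\label{eq:low2}
\end{align}

Given these, Lemma \ref{lem:jensen}(a) on the disc of radius $8s$ about $b$, with $z_1=b-s$, gives $O(s^2)$ zeros in $[b-2s,b]$.

Next apply Lemma \ref{lem:jensen}(b) to the disc with diameter $[b/2,b]$, on which $|\Psi|\le b^C$. On $[b/2+s,b-s]$ we have $b^{-0.8}\le\lambda\le b^{0.8}$. The point in \eqref{eq:low2} has $b^{-0.4}\le\lambda\le b^{-0.39}$, and $\lambda(b-b^{0.6})\sim b^{0.4}/2$. With $\Lambda=b^{0.42}$, the ranges attached to these two points cover $[b/2+s,b-s]$. So this interval contains $O(b^{0.42}\log b)$ zeros.
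\end{proof}

\begin{proof}[Proof of \eqref{eq:low1} and \eqref{eq:low2}]
Let $\theta\in[b/2,b]$ be deterministic, and put $\psi_\theta(x)=e^{\theta(x-b)}\varphi(x)/f(x)$. The sum $\sum_i\psi_\theta(X_i)$ has mean $e^{(b-\theta)^2/2}\le n^{1/4}$. By Lemma \ref{lem:ratio}(i) and Markov's inequality, whp
\begin{equation}\label{eq:linear}
\Psi(\theta)=\sum_i\psi_\theta(X_i)\frac{f(X_i)}{\hat f(X_i)}-e^{(b-\theta)^2/2}\le\int\psi_\theta\,d\alpha+n^{-1/20}.
\end{equation}
We also have, with $c_1=(2\pi)^{-1/2}/p_k$,
\begin{equation}\label{eq:cov}
n\,(\psi_\theta\psi_{\theta'}f)(b-y)=c_1\,r(b-y)^2\,e^{-(\theta+\theta'-b)y-y^2/2}.
\end{equation}

For \eqref{eq:low1}, let $\theta=b-t$ and $x_0=b-(\log b)/(2b)$. The probability that some observation exceeds $x_0$ is $O(b^{-1/2})$. If none does, then
$$\int_{x>x_0}\psi_\theta\,d\alpha\le-n\int_b^\infty\psi_\theta f=-\frac1{\sqrt{2\pi}}\int_0^\infty e^{-ty-y^2/2}\,dy\le-\frac ct.$$
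By \eqref{eq:cov}, the centered variable $\int_{x\le x_0}\psi_\theta\,d\alpha$ has variance $O(b^{-3/2})=o(t^{-2})$. Chebyshev's inequality and \eqref{eq:linear} give \eqref{eq:low1}.

For \eqref{eq:low2}, put $V(t)=\int_{x\le b}\psi_{b/2+t}\,d\alpha$. When there are no data beyond $b$, we have $\int\psi_{b/2+t}\,d\alpha\le V(t)$. For $t,t'\in[b^{0.6},b^{0.605}]$, \eqref{eq:cov} gives $\Cov(V(t),V(t'))\sim c_1/(t+t')$. So the correlation is asymptotic to
$$\frac{2\sqrt{tt'}}{t+t'}=\sech\Big(\frac{\log t-\log t'}2\Big).$$
The summands with $x\le b-(\log b)^2/b$ are $O(e^{-(\log b)^2/2})=o(t^{-1/2})$. The others contribute $O((\log b)^2/b)=o(1/t)$ to the variance. Hence Lindeberg's condition holds.

Fix $m$, and let $t_j=b^{0.6}(\log b)^j$ for $1\le j\le m$. The variables $\sqrt{t_j}\,V(t_j)$ converge jointly to independent centered normal variables of variance $c_1/2$. So the probability that $V(t_j)>-2/b$ for all $j\le m$ tends to $2^{-m}$. Since $m$ is arbitrary, \eqref{eq:linear} gives \eqref{eq:low2}.
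\end{proof}

\end{document}
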